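\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tg}{\tilde g}
\newcommand{\td}{\tilde d}
\newcommand{\tB}{\tilde B}
\allowdisplaybreaks

\begin{document}
\title{\Large\bf Q-curvature, volume doubling and polynomial growth harmonic functions on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that lower bounds for the Q-curvature and the scalar curvature of a complete four-manifold imply volume doubling and the $L^1$ Poincar\'e inequality, with universal constants. Nothing is assumed about the Weyl tensor, the total Q-curvature, the topology or collapsing. Gromov's precompactness theorem and the Margulis lemma therefore hold for this class of manifolds. When both curvatures are nonnegative, we obtain two-sided Gaussian bounds for the heat kernel, the strong Liouville theorem, and the finite dimensionality of the spaces of polynomial growth harmonic functions.
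\end{abstract}

{\bf Keywords:} Q-curvature, Volume doubling, Poincar\'e inequality, Harmonic functions.
\medskip

{\bf MSC2020:} 53C18, 53C21, 53C23, 58J35.

\section{Introduction}

Let $(M^n,g)$ be a complete manifold with $\Ric_g\geq -kg$, where $k\geq0$. By the theorems of Bishop--Gromov and Buser \cite{Bu}, every geodesic ball $B=B(x,r)$ with $kr^2\leq 1$ satisfies
\begin{equation}\label{VD}
V_g(B(x,2r))\leq C\,V_g(B(x,r))
\end{equation}
and, for all smooth functions $f$,
\begin{equation}\label{PI}
\int_B|f-f_B|\ud V_g\leq Cr\int_B|\nabla f|_g\ud V_g .
\end{equation}
Here $V_g$ is the Riemannian measure and $f_B$ is the average of $f$ over $B$. Much of the theory of Ricci curvature rests on these two inequalities. They imply Gromov's precompactness theorem and the Li--Yau heat kernel bounds (see \cite{SC}). They are also what Colding and Minicozzi \cite{CM} use to prove Yau's conjecture that the spaces
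$$\mathcal H_d(M,g)=\{f:\ \Delta_gf=0,\ |f(x)|\leq C_f(1+d_g(x,p))^d\}$$
are finite dimensional when $\Ric_g\geq0$. Surfaces of finite total curvature had been treated earlier by Li and Tam \cite{LT}.

For $n=2$ the hypothesis is a lower bound for the Gaussian curvature. For $n=4$, the counterpart of the Gaussian curvature in conformal geometry is Branson's Q-curvature
\begin{equation}\label{Q}
Q_g=-\frac16\left(\Delta_gR_g-R_g^2+3|\Ric_g|^2\right),
\end{equation}
which is usually considered together with a lower bound for the scalar curvature $R_g$. A basic problem is to decide how much metric geometry these two functions control.

For conformal metrics $e^{2w}|dx|^2$ on $\mr^4$ with finite total Q-curvature a great deal is known. Chang, Qing and Yang \cite{CQY} showed that $w$ is a logarithmic potential when $R_g\geq0$ near infinity, and they extended the Cohn-Vossen inequality to such normal metrics. Bi-Lipschitz parametrizations and isoperimetric inequalities were obtained in \cite{BHS,YW}. Motivated by \cite{LT} and by Yau's conjecture, M.~Li \cite{Li23} determined the volume entropy and the growth of distances for normal metrics, and he bounded the dimension of the spaces of polynomial growth polyharmonic functions. Li and Xu \cite{LX} proved that a complete normal metric with $Q_g\geq0$ has nonnegative sectional curvature. All these arguments use the flat background metric.

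Without conformal flatness, the known results are of a more global kind. Chang, Gursky and Yang \cite{CGY} proved that a closed four-manifold with $R_g>0$ and $Q_g>0$ is conformal to one of positive Ricci curvature. Jiang, Li and Wang \cite{JLW} recently found Bonnet--Myers theorems for the Q-curvature. For open manifolds with $R_g\geq0$ and $Q_g\geq 0$ that are not Ricci-flat, Li \cite{Li26} proved a Cohn-Vossen inequality and the finiteness of the fundamental group. To our knowledge, neither \eqref{VD} nor \eqref{PI} has been established under such hypotheses. Our main result gives both.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $(M^4,g)$ be a complete connected four-manifold with
\begin{equation}\label{hyp}
R_g\geq-k,\qquad Q_g\geq-k^2
\end{equation}
for some $k\geq0$. Then \eqref{VD} and \eqref{PI} hold for every $x\in M$ and every $r>0$ with $kr^2\leq1$.
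\end{theorem}

For $k=0$ there is no restriction on the radius, and we obtain the analogue of Yau's conjecture for the Q-curvature.

\begin{corollary}\label{cor:yau}
Let $(M^4,g)$ be complete and connected, with $R_g\geq0$ and $Q_g\geq0$. The following statements hold with universal constants $c,C>0$.
\begin{enumerate}[(i)]
\item For each $d\geq0$, $\dim\mathcal H_d(M,g)$ is bounded by a number that depends only on $d$.
\item Every positive harmonic function is constant, and the heat kernel satisfies
$$\frac{c\,e^{-Cd_g(x,y)^2/t}}{V_g(B(x,\sqrt t))}\leq p_t(x,y)\leq\frac{C\,e^{-cd_g(x,y)^2/t}}{V_g(B(x,\sqrt t))}.$$
\item If $V_g(B(x,r))\geq ar^4$ for all $x$ and $r$, then $|\partial\Omega|_g\geq ca^{1/4}V_g(\Omega)^{3/4}$ for all smooth bounded domains $\Omega$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:gromov}
\begin{enumerate}[(i)]
\item For each $k$, the pointed complete connected four-manifolds satisfying \eqref{hyp} form a precompact set in the pointed Gromov--Hausdorff topology.
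\item There is $\varepsilon_0>0$ such that a closed four-manifold satisfying \eqref{hyp} and $k\operatorname{diam}(M,g)^2\leq\varepsilon_0$ has virtually nilpotent fundamental group.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem}
Neither inequality in \eqref{hyp} can be dropped. For $k=0$ they imply that $-\frac12\Delta_g+\Ric_{\min}$ is a nonnegative operator \cite{CGY,Li26}, but this spectral condition does not imply \eqref{VD} either. Section \ref{sec:ex} gives examples. Under Kato conditions on the Ricci curvature, doubling and Poincar\'e inequalities follow from a bounded conformal change \cite{CMT,BRRT}. In our situation the conformal factor is $R_g$ plus a constant, and it has no bound. We do not obtain sharp constants, and we do not treat the kernel of the Paneitz operator.
\end{remark}

Theorem \ref{thm:main} is deduced from the following length comparison, which is in the spirit of the Gehring--Hayman theorem \cite{GH}.

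\begin{theorem}\label{thm:length}
There are universal constants $c_0,\ell_0>0$ with the following property. Let $(M^4,g)$ be complete and simply connected, with $R_g\geq-6$ and $Q_g\geq-1$. If $d_g(x,y)\leq c_0$, then every minimizing geodesic of the metric $(R_g+12)g$ from $x$ to $y$ has $g$-length at most $\ell_0$.
\end{theorem}

Volumes can be compared along the geodesics of $(R_g+12)g$, which were already used in \cite{JLW}. The difficulty is that these geodesics avoid the region where $R_g$ is large, while $g$ might have shortcuts through that region. Theorem \ref{thm:length} excludes such shortcuts.

The paper is arranged as follows. Section \ref{sec:geo} contains the estimates along geodesics. In Section \ref{sec:inf} we study the inf-convolutions of the logarithm of the shifted scalar curvature, which serve as barriers. In Section \ref{sec:short} we show that there are no shortcuts below the scale determined by the scalar curvature. In Section \ref{sec:neck} we show that far above this scale the manifold is a thin tube, and we prove Theorem \ref{thm:length}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}.

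\section{Geodesics of the scalar curvature metric}\label{sec:geo}

In Sections \ref{sec:geo}--\ref{sec:neck}, $(M^4,g)$ is complete and connected, and
\begin{equation}\label{H}
R_g\geq-6,\qquad Q_g\geq-1 .
\end{equation}
We set
$$u=\frac{R_g}6+2\geq1,\qquad v=\log u\geq0,\qquad\tg=ug,\qquad \mathrm dm=u\ud V_g=e^{-v}\ud V_{\tg}.$$
The metric $\tg$ is complete. We write $\td$ and $\tB$ for its distance and balls, and we call its minimizing geodesics \emph{segments}. Gradients, Hessians and norms without a subscript refer to $\tg$. The operator
$$L=u^{-1}\Delta_g=\Delta_{\tg}-\langle\nabla v,\nabla\cdot\rangle$$
is symmetric with respect to $m$, and its Bakry--\'Emery tensor is $\Ric_L=\Ric_{\tg}+\nabla^2v$.

Along a curve, $s$ is the $g$-arclength and $t$ is the $\tg$-arclength. A prime denotes $\mathrm d/\mathrm ds$ and a dot denotes $\mathrm d/\mathrm dt$. Positive constants $c,C$ are universal unless we say otherwise.

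Let $\rho$ be the least eigenvalue of $\Ric_g$ with respect to $\tg$, and let $\nu$ be a unit eigenvector for it. The next lemma refines \cite[Lemma 1.2]{CGY} and its version in \cite{JLW}. The term containing $\nu$ will be essential in Section \ref{sec:neck}.

\begin{lemma}
We have
\begin{equation}\label{Lv}
Lv+|\nabla v|^2\leq2\rho-\tfrac14\rho^2+Cu^{-2}\leq C-\tfrac18\rho^2,
\end{equation}
and, for every unit vector $e$,
\begin{equation}\label{BE}
\Ric_L(e,e)\geq\tfrac12|e\wedge\nabla v|^2+\tfrac1{32}|e\wedge\nu|^2-Cu^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $J=R_g/6$, and let $\Pi$ be the tensor that equals $g$ on $\nu^\perp$ and annihilates $\nu$. Expanding the square shows that \eqref{Q} is equivalent to
$$\Delta_gJ=-Q_g+2Ju\rho-\tfrac12|\Ric_g-2J\Pi|_g^2 .$$
Put $E=u^{-1}|\Ric_g-2u\Pi|_g$, so that $E\geq|\rho|$. Since $J=u-2$, Young's inequality gives
$$Lv+|\nabla v|^2=u^{-2}\Delta_gu\leq2\rho-\tfrac14E^2+Cu^{-2}.$$
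This proves \eqref{Lv}. The conformal transformation laws give $\Ric_L=\Ric_g-\frac12(Lv)\tg-\frac12\mathrm dv\otimes\mathrm dv$. Hence
$$\Ric_L(e,e)\geq\Ric_g(e,e)-\rho+\tfrac18E^2+\tfrac12|e\wedge\nabla v|^2-Cu^{-2}.$$
Finally, $\Ric_g(e,e)-\rho\geq(2-2E)^+|e\wedge\nu|^2$. Separating the cases $E\leq\frac12$ and $E>\frac12$ gives \eqref{BE}.
\end{proof}

We shall use two standard inequalities for a conformal metric $e^{2f}g$. Let $\psi$ be a smooth distance function of this metric and let $H$ be the $g$-mean curvature of its level sets. Set
$$\kappa=\frac{\Delta_g\psi}{|\nabla\psi|_g}=H+f',\qquad\mu=\frac{L\psi}{|\nabla\psi|}=\frac\kappa{\sqrt u}.$$
Along the gradient lines of $\psi$, Bochner's formula gives the Riccati inequality
\begin{equation}\label{ric0}
\kappa'\leq-\tfrac13H^2-Hf'+\Delta_gf-u\rho .
\end{equation}
Along a minimizing geodesic of $e^{2f}g$, the second variation formula of Shen and Ye \cite{SY} (see also \cite{JLW}) and Young's inequality give
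\begin{equation}\label{SY}
\int\left(u\rho-\Delta_gf-|\nabla f|_g^2\right)\zeta^2\ud s\leq4\int(\zeta')^2\ud s
\end{equation}
for all $\zeta$ vanishing at the endpoints. For $f=v/2$, \eqref{Lv} turns \eqref{ric0} into
\begin{align}
\kappa'&\leq-\tfrac43H^2+3H\kappa-2\kappa^2+C\leq-\tfrac5{16}\kappa^2+C,\label{ric1}\\
\dot\mu&\leq-\tfrac13(\mu+\dot v)^2+Cu^{-2}.\label{ric2}
\end{align}

\begin{lemma}\label{lem:seg}
Let $\gamma:[0,\ell]\to M$ be a segment parametrized by $s$.
\begin{enumerate}[(i)]
\item If $0<a\leq1$ and $a\leq s\leq\ell-2a$, the oscillation of $v$ on $\gamma[s,s+a]$ is at most $C$.
\item If $\ell\geq2$, then $s^2u(\gamma(s))\leq Cu(\gamma(1))$ for $0<s\leq1$.
\item Write $\mathrm dV_g=\mathcal A\ud s\ud\xi$ in the polar coordinates formed by the segments from $\gamma(0)$. If $\ell\leq T$ and $\ell/3\leq s<\ell$, then $\int_s^\ell\mathcal A\leq C(T)\ell\mathcal A(s)$ along $\gamma$.
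\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Lv} and \eqref{SY}, $\int(v')^2\zeta^2\leq C\int((\zeta')^2+\zeta^2)$. This gives (i). For the other parts take $\psi=\td(\gamma(0),\cdot)$. By \eqref{ric1},
\begin{equation}\label{kappa}
-C-\frac C{\ell-s}\leq\kappa\leq C+\frac Cs .
\end{equation}

(ii) Fix $s_0\in(0,1]$, and put $y=u^{-1/2}$ and $N(s)=y(s_0)/s_0+\max_{[s_0,s]}y$. For $s\leq1$, \eqref{ric2} and \eqref{kappa} show that $\mu\leq CN(s)$ and $\int(\mu+\dot v)^2\ud t\leq CN(s)$ on $[s_0,s]$. We have $2y'=\mu-(\mu+\dot v)$ and $\mathrm ds=y\ud t$. The Cauchy--Schwarz inequality therefore gives
$$N(s)\leq N(s_1)+CN(s)\sqrt{s-s_1}\qquad(s_0\leq s_1\leq s\leq1).$$
Iterating over a bounded number of short intervals, we get $y(1)\leq CN(s_0)\leq Cy(s_0)/s_0$.

(iii) For a suitable $C_1=C_1(T)$, the function $N=2C_1/\ell-\kappa$ lies between $C_1/\ell$ and $3C_1/(\ell-s)$ on $[\ell/3,\ell)$. By \eqref{ric1}, $N'\geq3HN-C(T)\ell^{-2}$. Hence
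$$(\log\mathcal A)'=H\leq\tfrac13(\log N)'+C(T)/\ell .$$
It follows that $\mathcal A(s_1)\leq C(T)\bigl(\ell/(\ell-s_1)\bigr)^{1/3}\mathcal A(s)$ for $s\leq s_1<\ell$. Integrating in $s_1$ gives (iii).
\end{proof}

\section{Inf-convolutions of the scalar curvature}\label{sec:inf}

We first recall some standard facts. Let $\omega^2\tg$ be a complete conformal metric with distance $d_\omega$. Let $\Psi\geq0$ be smooth on an open set $\Omega$ and tend to $+\infty$ at $\partial\Omega$, and put $\Psi=+\infty$ outside $\Omega$. The function
$$\psi(y)=\min_x\bigl(\Psi(x)+d_\omega(x,y)\bigr)$$
is locally semiconcave and satisfies $|\nabla\psi|\leq\omega$. An upper bound for $L\psi$ that holds almost everywhere therefore holds in the sense of distributions. We call a minimizer $x$ a \emph{foot} of $y$, and a $d_\omega$-shortest curve from $x$ to $y$ a \emph{ray}. At a foot we have $|\nabla\Psi|\leq\omega$. We parametrize rays by $t\in[0,\tau]$.

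\begin{enumerate}[(R1)]
\item For almost every $y$, one of two cases occurs. In the first, $y$ is its own foot, and $\nabla\psi=\nabla\Psi$ and $L\psi\leq L\Psi$ at $y$. In the second, $|\nabla\psi|=\omega$ at $y$, and the ray to $y$ carries a solution of \eqref{ric0} with
$$\omega(x)\mu(0)\leq L\Psi(x),\qquad L\psi(y)\leq\omega(y)\mu(\tau).$$
\item On $\{\psi<\Psi\}$ the measure $m$ disintegrates into measures $\theta\ud t$ on the maximal rays, and $\omega\theta\exp(-\int_0^t\mu)$ is nonincreasing.
\end{enumerate}

In (R1), $\mu$ is that of the distance function from the level set of $\Psi$ through $x$. Up to a constant, this distance function touches $\psi$ from above along the ray. The bound on $\mu(0)$ holds because the second derivative of $\Psi$ along the ray, in $d_\omega$-arclength, is nonnegative at $x$. For (R2) see \cite{Kl}. The preservation of Laplacian bounds under inf-convolution is studied systematically in \cite{MS}.

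For $\lambda>0$ we define
$$\phi_\lambda(y)=\min_z\bigl(v(z)+\lambda\td(z,y)\bigr),\qquad Z_\lambda=\{\phi_\lambda=v\}.$$
Thus $z\in Z_\lambda$ means that $v\geq v(z)-\lambda\td(z,\cdot)$ on $M$. A foot for $\phi_\lambda$ is called a \emph{$\lambda$-foot}. Every $\lambda$-foot $z$ lies in $Z_\lambda$, and
\begin{equation}\label{climb}
v\geq v(z)+\lambda t\quad\text{along its rays}.
\end{equation}

\begin{lemma}\label{lem:phi}
Almost everywhere, $L\phi_\lambda+|\nabla\phi_\lambda|^2\leq C$. Moreover, $L\phi_\lambda\leq-\frac34\lambda^2$ almost everywhere on $\{v-\phi_\lambda\geq C(\lambda)\}$.
\end{lemma}

\begin{proof}
On $Z_\lambda$ the first claim follows from \eqref{Lv}. On a ray we have $\lambda\mu(0)\leq C-\lambda^2$ and $u^{-2}\leq e^{-2\lambda t}$. So \eqref{ric2} gives $\lambda\mu(\tau)\leq C-\lambda^2$, which is the first claim off $Z_\lambda$.

Suppose that $\mu(\tau)>-\frac34\lambda$. Then \eqref{ric2} gives $\int(\mu+\dot v)^2\leq C(\lambda)$ and $\mu\geq-\frac34\lambda-C(\lambda)e^{-2\lambda t}$. At the end of the ray we obtain
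$$v-\phi_\lambda=\int_0^\tau(\dot v-\lambda)\ud t\leq C(\lambda)(1+\sqrt\tau)-\tfrac14\lambda\tau,$$
and the right side is bounded in terms of $\lambda$.
\end{proof}

A suitable average of the $\phi_\lambda$ can replace $v$ in \eqref{Lv}. Its advantage is that it may be much smaller than $v$.

\begin{lemma}\label{lem:W}
There is a universal power of two $\lambda_0\geq1$ such that the function
$$W=\sum_{j\geq0}2^{-j-1}\phi_{2^j\lambda_0}$$
satisfies, almost everywhere and for all $0<\varepsilon\leq\frac13$,
$$(1-\varepsilon)\left(LW+\tfrac12|\nabla W|^2\right)\leq2\rho+8\varepsilon^2+Cu^{-2}.$$
\end{lemma}

\begin{proof}
On a compact set $\phi_\lambda=v$ for large $\lambda$, so $W$ is locally semiconcave. On $Z_{\lambda_0}$ the inequality follows from \eqref{Lv}. At any other point, let $n\geq1$ be the least integer such that the point lies in $Z_{2^n\lambda_0}$. Apply Jensen's inequality, Lemma \ref{lem:phi} for $j<n$, and \eqref{Lv} for $j\geq n$. We get
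$$LW+\tfrac12|\nabla W|^2\leq C-2^{n-3}\lambda_0^2-2^{-n-3}\rho^2 .$$
If $\lambda_0$ is large, the right side is at most $-3|\rho|$.
\end{proof}

The measure $m$ need not be uniformly doubling on $\tg$-balls. The next lemma shows that it is doubling around the points of $Z_\lambda$, at the scale $1/\lambda$.

\begin{lemma}\label{lem:cell}
There is a universal $D_0\geq1$ such that, for $\lambda\geq1$ and $z\in Z_\lambda$, the \emph{cell}
$$\Omega_z=\{\lambda\td(z,\cdot)+|v-v(z)|<D_0\}$$
has the following properties for every $K\geq D_0$.
\begin{enumerate}[(i)]
\item The first Dirichlet eigenvalue of $-L$ on $\Omega_z$ is at most $C\lambda^2$.
\item Let $\psi$ be locally semiconcave, with $|\nabla\psi|\leq1$ and $L\psi\leq N$ on $\Omega_z$, where $N\geq\lambda$. Then
$$m(\Omega_z\cap\{L\psi\geq-CN\})\geq c(K)\,m(\tB(z,K/\lambda)).$$
In particular, $m(\Omega_z)\geq c(K)\,m(\tB(z,K/\lambda))$.
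\item Let $\lambda=1$. If $0\leq f\leq1$ is Lipschitz and $Lf\leq\eta$ on $M$ for a constant $\eta\geq0$, then
$$\fint_{\tB(z,K)}f\ud m\leq C(K)\Bigl(\eta+\inf_{\tB(z,K)}f\Bigr)^{1/2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $t\in(0,1]$ is the time of the semigroup $P_t=e^{tL}$. Since $\Ric_L\geq-C$, this semigroup is conservative and $|\nabla P_tf|\leq e^{Ct}P_t|\nabla f|$; see \cite{BGL}. Wang's Harnack inequality \cite{FW} gives
\begin{equation}\label{wang}
(P_tf(x))^2\leq e^{C\td(x,y)^2/t}P_tf(y)\qquad(0\leq f\leq1).
\end{equation}

Let $h_0=\chi^4$ be a probability density, where $\chi$ is smooth and supported in $\{\lambda\td(z,\cdot)+|v-v(z)|<1\}$. Put $h=P_th_0$ and
$$I(t)=\int|\nabla\log h|^2h\ud m,\qquad G(t)=\int|\nabla v|^2h\ud m,\qquad E(t)=\int\td(z,\cdot)h\ud m .$$
By \eqref{Lv}, Dynkin's formula and Fatou's lemma,
\begin{equation}\label{dynkin}
\int vh\ud m+\int_0^tG\leq v(z)+C .
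\end{equation}
Since $z\in Z_\lambda$, this implies $\int_0^tG\leq C+\lambda E(t)$.

The gradient estimate shows that $\int|\nabla\log h|^4h\ud m$ is bounded in $t$. This justifies the integrations by parts in
$$\frac{\mathrm dI}{\mathrm dt}\leq CI-2\int|\nabla^2\log h|^2h\ud m,\qquad\int(\Delta_{\tg}\log h)h\ud m=-I+\int\langle\nabla v,\nabla h\rangle\ud m .$$
Thus $e^{-Ct}I$ is nonincreasing, and $\mathrm dI/\mathrm dt\leq CI-I^2/8$ whenever $G\leq I/4$. The times in $[0,t]$ with $G\leq I/4$ therefore have measure at most $C/I(t)$. The other times have measure at most $C\int_0^tG/I(t)$. Hence
$$tI(t)\leq C(1+\lambda E(t)).$$
Since $\mathrm dE/\mathrm dt\leq\sqrt I$, we conclude that $\lambda E\leq C$ for $t\leq\lambda^{-2}$.

We can now fix $t\in[\frac12\lambda^{-2},\lambda^{-2}]$ with $I+G\leq C\lambda^2$. By \eqref{dynkin} and $z\in Z_\lambda$, the function $D=\lambda\td(z,\cdot)+|v-v(z)|$ satisfies $\int Dh\ud m\leq C$. Choose $D_0$ so that $\{D\leq D_0/2\}$ has $hm$-measure at least $3/4$, and put $\zeta=(1-D/D_0)^+$.

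The test function $\zeta\sqrt h$ proves (i). In the situation of (ii),
$$\int\zeta(N-L\psi)h\ud m\leq N+\int|\nabla(\zeta h)|\ud m\leq CN .$$
So the set $F$ in (ii) satisfies $\int_Fh\ud m\geq\frac12$, and $P_t1_F\geq\frac12$ at some point of the support of $\chi$. By \eqref{wang}, $P_t1_F\geq c(K)$ on $\tB(z,K/\lambda)$. Integrating over this ball proves (ii). For (iii), the same lower bound gives
$$c(K)\int_{\tB(z,K)}f\ud m\leq\int fP_t1_{\Omega_z}\ud m=\int_{\Omega_z}P_tf\ud m .$$
It remains to use \eqref{wang} and $P_tf\leq f+\eta$.
\end{proof}

\begin{definition}\label{def}
Let $\omega$ be either the constant $1$ or $(1+v/100)^{-5/4}$. Choose a smooth subdomain of $\Omega_z$ whose first Dirichlet eigenvalue is at most $C\lambda^2$, and let $\varphi$ be the positive eigenfunction with maximum $1$. The inf-convolution $\psi$ of $\Psi=-\lambda^{-1}\omega(z)\log\varphi$ is called the \emph{$\omega^2\tg$-distance from the cell $\Omega_z$}.
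\end{definition}

On $\Omega_z$ the function $\omega$ is comparable to $\omega(z)$, and $L\Psi\leq C\lambda\omega(z)+\lambda|\nabla\Psi|^2/\omega(z)$. Hence $L\Psi\leq C\lambda\omega$ at every foot. So all rays start in $\Omega_z$ with
\begin{equation}\label{start}
\mu(0)\leq C\lambda .
\end{equation}
Moreover $|\psi-d_\omega(z,\cdot)|\leq D_0$, and the ray to $y$ has $d_\omega$-length at most $\psi(y)$.

\section{Length comparison at the scale of the scalar curvature}\label{sec:short}

In this section
$$\omega=(1+v/100)^{-5/4},\qquad\hat g=\omega^2\tg\geq g,$$
and $\hat d$, $\hat B$ are the distance and balls of $\hat g$. By \eqref{climb}, every point lies at bounded $\hat d$-distance from its $\lambda$-feet when $\lambda\geq1$. We fix $T\geq1$ and a point $p$ with $v(p)\leq T$. \emph{Constants in this section may depend on $T$.}

Put $\epsilon=\frac5{2(v+100)}$. Then $\hat g=e^{2F(v)}g$, where $F_v=\frac12(1-\epsilon)$ and $F_{vv}=\epsilon^2/5$. For this metric, \eqref{Lv} and \eqref{ric0} give
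\begin{align*}
\dot\mu&\leq-\tfrac13\mu^2-\left(\tfrac13F_v+\tfrac12\right)\mu\dot v-\left(F_v-\tfrac23F_v^2-F_{vv}\right)\dot v^2+C(\epsilon^2+u^{-2})\\
&\leq-\tfrac13X^2+\tfrac12\epsilon^2\dot v^2+C(1+v)^{-2}.
\end{align*}
Here
$$X=\mu+\dot U,\qquad U=v-\tfrac58\log(1+v/100),$$
so that $\dot U=(1-\epsilon/4)\dot v$. Let $\Phi(v)=\int_0^v4\epsilon^2(1-\epsilon/4)$. This function is bounded, and $\dot\Phi=4\epsilon^2(X-\mu)$. Since $\dot v^2\leq4(X^2+\mu^2)$, we obtain
\begin{equation}\label{ric3}
\frac{\mathrm d}{\mathrm dt}\left(e^{\Phi}\mu\right)\leq-\tfrac14X^2+C(1+v)^{-2}.
\end{equation}
This inequality is unchanged when the curve is reversed and $\mu$ is replaced by $-\mu$. Its error term has bounded integral on a curve of bounded $\hat g$-length.

\begin{lemma}\label{lem:ode}
Suppose that \eqref{ric3} holds for $t\in[0,\tau]$ along a curve of $\hat g$-length at most $T$, and that $\mu(0)\leq N$ with $N\geq1$. Then $\mu\leq CN$. If also $\mu(\tau)\geq-N$ and $v(0)\leq T$, then, with $\Theta=\log(2+N)$,
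$$|\mu|\leq CN,\qquad\tau\leq C\Theta^5(1+v(\tau)),\qquad\int_0^\tau|X|\ud t\leq C\Theta^3(N+v(\tau))^{1/2}.$$
\end{lemma}

\begin{proof}
Integrating \eqref{ric3} gives the bounds on $\mu$ and $\int X^2\leq CN$. Dividing by $1+e^\Phi|\mu|$ before integrating gives
\begin{equation}\label{budget}
\int_0^\tau\frac{X^2}{1+|\mu|}\ud t\leq C\Theta .
\end{equation}
Let $k=C_1\Theta^4$ with $C_1$ large, and let $\beta=k^{-1/2}$. The set $\{v\leq2k\}$ has $t$-measure at most $Ck^{5/4}$.

We claim that $\mu\leq-\beta$ wherever $v\geq2k$. Suppose that this fails at a time $t_2$. Let $t_0$ be the last time before $t_2$ with $v=k$, and let $t_1$ be the first time after $t_0$ with $v=2k$. On $[t_0,t_2]$ the error term in \eqref{ric3} has integral at most $Ck^{-3/4}\leq\beta$. Hence $\mu\geq-C\beta$ there, and
$$\dot U=X-\mu\leq\frac{X^2}{\beta(1+|\mu|)}+C\beta .$$
Integrating over $[t_0,t_1]$ gives $k/2\leq C\Theta k^{1/2}+Ck^{3/4}$. This is false for large $C_1$, so the claim holds.

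On $\{v>2k\}$ we have $|\mu|=\dot U-X$, and so $|\mu|\leq2\dot U+X^2/|\mu|$. The integral of $\dot U$ over this set is at most $v(\tau)$. By \eqref{budget},
$$\int_{\{v>2k\}}\frac{X^2}{|\mu|}\leq C\Theta^3,\qquad\int_{\{v>2k\}}|\mu|\leq2v(\tau)+C\Theta^3 .$$
The bound on $\tau$ follows because $|\mu|\geq\beta$ on this set. The bound on $\int|X|$ follows by applying the Cauchy--Schwarz inequality on $\{v>2k\}$ and on its complement.
\end{proof}

\begin{lemma}\label{lem:linear}
Every $w\in\hat B(p,T)$ satisfies $\td(p,w)\leq C(1+v(w))$.
\end{lemma}

\begin{proof}
Let $z_0$ and $z$ be $1$-feet of $p$ and $w$. Then $\td(p,z_0)\leq T$, $\td(w,z)\leq v(w)$ and $\hat d(z_0,z)\leq C$. We may assume that the cells $\Omega_{z_0}$ and $\Omega_z$ are disjoint.

Let $\psi$ be the $\hat g$-distance from $\Omega_{z_0}$. By \eqref{start} and Lemma \ref{lem:ode}, $L\psi\leq C\omega$ on $\Omega_z$. Lemma \ref{lem:cell}(ii), applied to $c\psi/\omega(z)$, yields a ray that ends in $\Omega_z$ with $\mu(\tau)\geq-C$. By Lemma \ref{lem:ode}, its $\tg$-length is at most $C(1+v(z))\leq C(1+v(w))$.
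\end{proof}

We call a point \emph{$K$-good} if, for every $\lambda\in\{1,2,4,\dots\}$, all its $\lambda$-feet $z$ satisfy $v(z)\leq K+\lambda^{3/4}$. If $z$ is a $2\lambda$-foot of $w$, then $\phi_\lambda(w)\leq\frac12v(z)+\frac12\phi_{2\lambda}(w)$. Iterating this, we get $\phi_\lambda\leq K+C\lambda^{3/4}$ at a $K$-good point for all these $\lambda$. Consequently,
\begin{equation}\label{good}
W\leq K+C\quad\text{at every $K$-good point}.
\end{equation}
The remaining points form a very small set.

\begin{lemma}\label{lem:bad}
Given $\alpha\in(0,1]$ and $\delta>0$, there is $K=K(T,\alpha,\delta)$ with the following property. The points of $\hat B(p,T)$ that are not $K$-good can be covered by balls of the metric $u^{1-\alpha}g$ whose radii have sum at most $\delta$.
\end{lemma}

\begin{proof}
For $\lambda\geq1$, the $\lambda$-feet of the points of $\hat B(p,T)$ lie in a ball $\hat B(p,C)$. Let $k$ be a large integer and let $1\leq\lambda\leq k^{4/3}$. Choose a maximal $4D_0/\lambda$-separated subset $z_1,\dots,z_n$, with respect to $\td$, of
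$$Z_\lambda\cap\hat B(p,C)\cap\{k\leq v<k+1\}.$$
We claim that
\begin{equation}\label{count}
n\leq\exp(4k^{3/4}).
\end{equation}
Let $z_0$ be a $1$-foot of $p$. Put $m_0=m(\tB(z_0,2D_0))$ and $m_i=m(\tB(z_i,2D_0/\lambda))$ for $i\geq1$.

Consider first the $\hat g$-distance from $\Omega_{z_0}$. As in the previous proof, each $\Omega_{z_i}$ contains a set $F_i$ with $m(F_i)\geq cm_i$ whose points are reached by rays with $\mu(\tau)\geq-C\lambda$. Apply Lemma \ref{lem:ode} with $N=C\lambda$ to such a ray. Since $U(\tau)-U(0)=k+O(\log k)$, we obtain
$$|\mu|\leq C\lambda,\qquad\Bigl|k+\int_0^\tau\mu\ud t\Bigr|\leq k^{3/4},\qquad\frac1\lambda\leq\tau\leq k^2 .$$
By (R2), $\theta(\tau)\leq Ck^{5/4}e^{-k+k^{3/4}}\theta(t)$ for $0<t<1/\lambda$. These initial pieces of the rays lie in $\tB(z_0,2D_0)$, and the sets $F_i$ are disjoint. Integrating over the rays gives
$$\sum_{i=1}^nm_i\leq e^{-k+2k^{3/4}}m_0 .$$

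Next consider the $\hat g$-distance from $\Omega_{z_i}$. The rays that end in $\Omega_{z_0}$ satisfy $\mu\leq C\lambda$. By Lemma \ref{lem:cell}(ii), a subset of $\Omega_{z_0}$ of measure at least $cm_0$ is reached with $\mu(\tau)\geq-C\lambda$. We apply Lemma \ref{lem:ode} to the reversed rays. This gives the same three bounds, with $k$ replaced by $-k$ on the left side of the second. Hence
$$m_0\leq e^{k+2k^{3/4}}m_i ,$$
and \eqref{count} follows.

A point that is not $K$-good has a $\lambda$-foot in one of the sets above, with $k\geq K$ and $\lambda$ a power of two. By \eqref{climb} and $z_i\in Z_\lambda$, its distance from some $z_i$ in the metric $u^{1-\alpha}g=u^{-\alpha}\tg$ is at most $C(\alpha)e^{-\alpha k/2}$. The sum of the radii is therefore at most
$$C(\alpha)\sum_{k\geq K}k\exp(4k^{3/4}-\alpha k/2),$$
which tends to zero as $K\to\infty$.
\end{proof}

\begin{theorem}\label{thm:short}
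There is $c=c(T)>0$ such that $B(x,c)\subset\hat B(x,1)$ for every $x\in\hat B(p,T)$. Moreover, for every $\delta>0$, the ball $B(x,\delta)$ contains a point at which $v\leq C(T,\delta)$.
\end{theorem}

\begin{proof}
We apply Lemmas \ref{lem:linear} and \ref{lem:bad} on $\hat B(p,T+2)$. By Lemma \ref{lem:linear}, we can fix $\lambda=\lambda(T)\leq1$ so small that $\phi_\lambda\leq C+v/2$ on this ball. By Lemma \ref{lem:phi}, we then have $L\phi_\lambda+\frac12|\nabla\phi_\lambda|^2\leq-\lambda^2/4$ on the part of the ball where $v\geq C$. Set
$$\varepsilon=\frac{\lambda^2}{128},\qquad2f=(1-\varepsilon)W+\frac\varepsilon2\phi_\lambda,\qquad\bar g=e^{2f}g .$$
Since $0\leq\phi_\lambda\leq W\leq v$, we have $g\leq\bar g\leq u^{1-\varepsilon/2}g$ and $\bar g\leq e^Wg$. Lemma \ref{lem:W} and convexity give
\begin{equation}\label{coercive}
u\rho-\Delta_gf-|\nabla f|_g^2\geq cu-C\quad\text{on }\hat B(p,T+2).
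\end{equation}
This is a linear differential inequality for $e^f$ with continuous coefficients. By heat kernel smoothing, $f$ is a uniform limit of smooth functions that satisfy \eqref{coercive}, with a larger $C$, on the closure of $\hat B(x,1)$. In what follows we replace $f$ by such an approximation.

Suppose that a curve $\sigma$ of $g$-length $l$ runs inside the closure of $\hat B(x,1)$ from $x$ to a point $y$ with $\hat d(x,y)=1$. Let $\delta_1$ be small, and take $K$ from Lemma \ref{lem:bad} for $\alpha=\varepsilon/2$ and $\delta_1$. Consider the values of $d_{\bar g}(x,\cdot)$ on $\sigma$. Those taken in the covering balls form a set of measure at most $3\delta_1$. By \eqref{good}, the others form a set of measure at most $e^{K+C}l$. If $l\leq\delta_1e^{-K-C}$, we get $d_{\bar g}(x,y)\leq4\delta_1$.

Take a $\bar g$-minimizing geodesic from $x$ to $y$, and stop it when it first reaches $\hat d(x,\cdot)=1$. Its $g$-length $\ell$ is at most $5\delta_1$. For $j\geq1$ put $s_j=2^{-j}\ell$, and let $I_j$ be the set of parameters whose distance from $\{0,\ell\}$ lies in $[s_j/2,s_j]$. By \eqref{SY} and \eqref{coercive}, $\int_{I_j}u\ud s\leq C/s_j$. Also
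$$\omega\sqrt u\leq s_j^{-1/2}+C|\log s_j|^{-5/4}\sqrt u .$$
The $\hat g$-length of the geodesic is therefore at most
$$C\sum_j\left(s_j^{1/2}+|\log s_j|^{-5/4}\right)\leq C|\log\delta_1|^{-1/4}.$$
This is less than $1$ for small $\delta_1$, which is a contradiction. Thus $l\geq c(T)$, and the first assertion is proved.

For the second assertion we may assume that $\delta\leq c$ and $p\notin B(x,\delta)$. Then $B(x,\delta/2)$ cannot be covered by $g$-balls whose radii have sum $\delta/8$. So it contains a $K$-good point, with $K=K(T,\delta)$. By \eqref{climb}, a $\lambda'$-foot of this point lies within $g$-distance $2/\lambda'$ of it. It remains to take for $\lambda'$ the least power of two greater than $4/\delta$.
\end{proof}

We shall need a rescaled form of these results. For any point $p\in M$, put $r_p=u(p)^{-1/2}$.

\begin{corollary}\label{cor:scaled}
Let $p,x\in M$. Suppose that either $p$ is a $1$-foot of $x$, or $p$ is joined to $x$ by a curve of $\tg$-length at most $T$ on which $v\geq v(p)-T$. Then every $w\in B(x,c(T)r_p)$ satisfies
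$$\td(p,w)\leq C(T)\left(1+(v(w)-v(p))^+\right),$$
and every ball $B(w,\delta r_p)$ contains a point at which $v\leq v(p)+C(T,\delta)$.
\end{corollary}

\begin{proof}
The metric $g^*=u(p)g$ satisfies \eqref{H}. Its function $u^*$ is given by $u(p)u^*=u-2+2u(p)$, so $u(p)u^*$ lies between $\max\{u,u(p)\}$ and three times that number. Hence
$$0\leq v^*-(v-v(p))^+\leq\log3,\qquad\tg\leq\tg^*\leq3e^{(v(p)-v)^+}\tg .$$
In both cases it follows that $\hat d^*(p,x)\leq C(T)$. Apply Theorem \ref{thm:short} and Lemma \ref{lem:linear} to $g^*$.
\end{proof}

\section{Necks and length comparison at large scales}\label{sec:neck}

In this section $\gamma:[0,\ell]\to M$ is a segment parametrized by $s$, with $\ell\geq6$. By Lemma \ref{lem:seg}(i), $v$ has bounded oscillation on $\gamma[1,5]$.

\begin{lemma}\label{lem:typical}
If $q\in\gamma[1,4]$ and $z$ is a $1$-foot of $q$, then $\td(q,z)\leq v(q)-v(z)\leq C$. Consequently,
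\begin{equation}\label{cone}
v\geq v(q)-C-\td(q,\cdot)\quad\text{on }M .
\end{equation}
\end{lemma}

\begin{proof}
Put $a=v(q)-v(z)$, and let $w$ be the point of $\gamma$ at $g$-arclength $cr_z$ after $q$. Corollary \ref{cor:scaled} gives
$$ce^{a/2}\leq\td(q,w)\leq\td(z,q)+\td(z,w)\leq C(1+a).$$
Hence $a\leq C$, and \eqref{cone} follows from $z\in Z_1$.
\end{proof}

The next lemma is an almost splitting argument, modelled on that of Cheeger and Colding \cite{CC}. Lemma \ref{lem:cell} takes the place of volume comparison, and the term containing $\nu$ in \eqref{BE} bounds the cross-section.

\begin{lemma}\label{lem:neck}
There is a universal $D_1$ such that, for all $K,\lambda\geq1$, there is $\Lambda=\Lambda(K,\lambda)$ with the following property. If $q\in\gamma[2,3]$ and $u(q)\geq\Lambda$, then every $z\in Z_\lambda\cap\tB(q,K)$ satisfies
$$\td(z,\gamma)\leq D_1,\qquad|v(z)-v(q)|\leq D_1 .$$
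\end{lemma}

\begin{proof}
Fix $K$ and $\lambda$, and consider a sequence of such configurations with $u(q)\to\infty$. We show that the conclusion eventually holds.

Let $z_0$ be a $1$-foot of $q$, and multiply $m$ by a constant so that $m(\Omega_{z_0})=1$. By Lemma \ref{lem:cell}(ii), each ball $\mathcal B=\tB(q,K')$ of fixed radius has bounded measure, and $m(\Omega_z)$ is bounded below. Let $x_\pm$ be the points of $\gamma$ at $\tg$-distance $l=\sqrt{v(q)}$ after and before $q$. They lie in $\gamma[1,4]$. Put $b_\pm=\td(x_\pm,\cdot)-l$. By \eqref{cone}, $lu^{-2}\to0$ uniformly on $\tB(q,4l)$. So the error terms in \eqref{BE} and \eqref{ric2} are negligible below.

\medskip
{\bf Step 1.} \emph{We have $Lb_\pm\leq o(1)$ on $\mathcal B$.}

Constants in this step depend on $K'$. Consider a segment from $x=x_\pm$ to $y\in\mathcal B$. Corollary \ref{cor:scaled}, applied to $q$ and $y$, shows that $d_g(x,y)\geq cr_q$. Take $a=c'r_q$ with $c'$ small. By Lemma \ref{lem:seg}(i), $u$ is comparable to a constant $u_1$ on the part $a\leq s\leq2a$ of the segment. Corollary \ref{cor:scaled} at $x$ gives
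$$a\sqrt{u_1}\leq C\left(1+\log^+(u_1/u(x))\right),$$
and so $u_1\leq Cu(x)$. The same corollary now shows that $t\leq C$ at $s=a$. Then \eqref{cone} at $x$ gives $u_1\geq cu(x)$, and \eqref{kappa} gives $\mu\leq C$ at $s=a$.

Suppose that $\mu\geq\eta$ at $y$, for a fixed $\eta>0$. On the rest of the segment, \eqref{ric2} gives $\mu\geq\eta/2$ and $\int(\mu+\dot v)^2\leq C$. Thus $v(y)\leq v(q)+C\sqrt l-\eta l/3$, which contradicts \eqref{cone}.

\medskip
{\bf Step 2.} \emph{The total variations of the measures $Lb_\pm$ on $\mathcal B$ tend to zero.}

The excess $e=b_++b_-$ is nonnegative and vanishes at $q$. Let $\psi$ be the $\tg$-distance from $\Omega_{z_0}$. By \eqref{start} and \eqref{ric2}, eventually $L\psi\leq C$ on any fixed ball. For fixed $\delta>0$, the function $f=\min\{e+\delta\psi,1\}$ therefore satisfies $Lf\leq C\delta+o(1)$ on $M$ and $f(q)\leq C\delta$. By Lemma \ref{lem:cell}(iii), $e\to0$ in measure on every fixed ball.

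Let $\zeta$ be a Lipschitz cutoff equal to $1$ on $\mathcal B$. Testing $Le\leq o(1)$ with $\zeta(\delta-e)^+$ gives $\int_{\{e<\delta\}}\zeta|\nabla e|^2\leq C(K')\delta$. Hence $\nabla e\to0$ in measure on every fixed ball, and so $\int\zeta Le\to0$. Together with Step 1, this proves the claim.

\medskip
{\bf Step 3.} \emph{Harmonic replacement.}

Let $b=b_-$, and let $h$ solve $Lh=0$ in $\mathcal B$ with boundary values $b$. Since $|h-b|\leq2K'$, Step 2 gives
$$\int_{\mathcal B}|\nabla h-\nabla b|^2\ud m=\int_{\mathcal B}(h-b)Lb\longrightarrow0 .$$
In particular, $w=|\nabla h|\to1$ in $L^2$. Bochner's formula and \eqref{BE} give
\begin{equation}\label{bochner}
\tfrac12Lw^2\geq\Gamma-o(1)w^2,\qquad\Gamma=|\nabla^2h|^2+\tfrac12|\nabla h\wedge\nabla v|^2+\tfrac1{32}|\nabla h\wedge\nu|^2 .
\end{equation}
Testing with the square of a cutoff shows that $\nabla w$ is bounded in $L^2$ on smaller balls. By Kato's inequality, $Lw\geq-o(1)w$. The Caccioppoli inequality for $(w-1+\delta)^+$ then shows that $\nabla w\to0$ in measure. Hence $w\nabla w\to0$ in $L^1$ on smaller balls. Testing \eqref{bochner} once more, we find that $\Gamma\to0$ in $L^1(\tB(q,K'/2))$. Since $\langle\nabla v,\nabla h\rangle=\Delta_{\tg}h$, we also have $w^2|\nabla v|^2\leq4\Gamma$.

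\medskip
{\bf Step 4.} \emph{The cross-section is bounded.}

Let $q'$ be the point of $\gamma$ between $x_-$ and $x_+$ with $b(q')=b(z)$, and let $z'$ be a $1$-foot of $q'$. If $\Omega_z$ meets $\Omega_{z'}$, the conclusion follows from Lemma \ref{lem:typical}. Otherwise consider the rays of the $\tg$-distance from $\Omega_{z'}$ that end in $\Omega_z$. For large $K'$ they stay in $\tB(q,K'/2)$, and they satisfy $\mu\leq C$. By (R2), for every function $G\geq0$,
$$\int_{\Omega_z}\Bigl(\int_0^{\tau(y)}G\ud t\Bigr)\ud m(y)\leq C(K)\int_{\tB(q,K'/2)}G\ud m .$$
We can therefore choose one of these rays, $\sigma$, such that $w\to1$ at its endpoint and
$$\int_\sigma\left(\Gamma+|\nabla h-\nabla b|^2\right)\ud t\to0 .$$
Then $w\to1$ uniformly on $\sigma$, and $\int_\sigma\dot v^2\to0$. So $|v(z)-v(z')|\leq2D_0+o(1)$, which gives the second assertion.

The derivative $\dot h$ is constant on $\sigma$ up to $o(1)$. By the choice of $q'$, its integral is bounded by a universal constant. If the length $\tau$ of $\sigma$ exceeds a universal constant, we thus have $|\dot h|\leq\frac12$. Outside a set of times of measure $o(1)$ we have $\nabla h=\pm\nu+o(1)$, and therefore $\Ric_L(\dot\sigma,\dot\sigma)\geq\frac1{65}$ by \eqref{BE}. At the remaining times $\Ric_L(\dot\sigma,\dot\sigma)\geq-o(1)$. The second variation formula with $\zeta=\sin(\pi t/\tau)$ reads
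$$\int\zeta^2\Ric_L(\dot\sigma,\dot\sigma)\ud t\leq\int\left(3\dot\zeta^2-2\zeta\dot\zeta\dot v\right)\ud t .$$
It gives $\tau^2\leq195\pi^2+o(1)$. Thus $\td(z,q')$ is bounded by a universal constant.
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that $M$ is simply connected. There are universal $\Lambda_0$ and $c>0$ such that $u(\gamma(1))\geq\Lambda_0$ implies $d_g(\gamma(0),\gamma(\ell))\geq c$.
\end{lemma}

\begin{proof}
Put $v_0=v(\gamma(2))$, $r=r_{\gamma(2)}$ and $b=\td(\gamma(0),\cdot)$. Let
$$Y=\{y:\ \td(y,\gamma)\leq D_2,\ |v(y)-v_0|\leq D_2\},$$
where $D_2$ is $D_1$ plus a universal bound for the oscillation of $v$ on $\gamma[1,4]$. Then $\gamma[1,4]\subset Y$. Take $a=c'r$, with $c'$ so small that Corollary \ref{cor:scaled} applies on $B(y,5a)$ for every $y\in Y$. Thus
\begin{equation}\label{attach}
\td(y,w)\leq C\left(1+(v(w)-v_0)^+\right)\qquad\text{if }y\in Y,\ d_g(y,w)\leq4a .
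\end{equation}
In particular, there is a universal $C_1$ such that $|b(y)-b(y')|\leq C_1$ whenever $y,y'\in Y$ and $d_g(y,y')\leq4a$. For $q\in\gamma[2,3]$, put
$$Y_q=Y\cap\{|b-b(q)|\leq C_1\}\subset\tB(q,C),\qquad N_q=\{d_g(\cdot,Y_q)<2a\}.$$

We claim that every $w\in N_q$ lies within $g$-distance $a/2$ of $Y$, provided $\Lambda_0$ is large. By Corollary \ref{cor:scaled}, there is $w'\in B(w,a/4)$ with $v(w')\leq v_0+C$. By \eqref{attach}, $\td(q,w')\leq C$. Let $z$ be a $\lambda$-foot of $w'$, where $\lambda\geq2$. Then \eqref{cone} gives $\td(z,w')\leq C/\lambda$ and $d_g(z,w')\leq Cr/\lambda$. Fix a universal $\lambda$ for which the last bound is at most $a/4$. Lemma \ref{lem:neck} shows that $z\in Y$, and the claim follows.

Choose a smooth open set $O_q$ between the $a$-neighbourhood and the $\frac32a$-neighbourhood of $Y_q$. Let $w\in\partial O_q$. By the claim, $Y\cap B(w,a)$ is nonempty. This set misses $Y_q$, so $b-b(q)$ has a single sign on it. The sign is locally constant in $w$. Thus $\partial O_q$ is a disjoint union of two closed hypersurfaces $S_q^+$ and $S_q^-$.

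Let $0<\delta\leq1$. For $w\in\gamma[\delta,1]\cup\gamma[4,\ell-\delta]$, Lemma \ref{lem:seg}(i) gives
$$\td(q,w)\geq c\delta\max\{u(w),u(q)\}^{1/2}.$$
If $\Lambda_0$ is large in terms of $\delta$, then \eqref{attach} shows that $w\notin N_q$. Hence the arc $\gamma[\delta,\ell-\delta]$ starts and ends outside $N_q$. It passes through $q\in O_q$, and it meets $\partial O_q$ only in $S_q^-$ before $q$ and only in $S_q^+$ after $q$. Its intersection number with $S_q^+$ is therefore odd.

Let $\sigma$ be the curve with the same endpoints that consists of $\gamma[0,\delta]$, a $g$-shortest curve from $\gamma(0)$ to $\gamma(\ell)$, and $\gamma[\ell-\delta,\ell]$. Since $M$ is simply connected, $\sigma$ also meets $S_q^+$. So it has $g$-length at least $a/2$ inside $N_q$. The arc $\gamma[2,3]$ contains at least $c/r$ points $q$ at mutual $\tg$-distance at least $4C_1$, and their sets $N_q$ are disjoint. It follows that
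$$d_g(\gamma(0),\gamma(\ell))+2\delta\geq c_1,$$
where $c_1\in(0,1]$ is universal and independent of $\delta$. Take $\delta=c_1/4$.
\end{proof}

{\bf Proof of Theorem \ref{thm:length}:}
\begin{proof}
Note that $(R_g+12)g=6\tg$. Let $\gamma:[0,\ell]\to M$ be a segment from $x$ to $y$ with $\ell\geq6$, and put $p=\gamma(1)$ and $p'=\gamma(\ell-1)$. If $c_0$ is small, Lemma \ref{lem:cross}, applied to $\gamma$ and to its reverse, gives $u(p),u(p')\leq\Lambda_0$.

With $\omega$ as in Section \ref{sec:short}, $\omega\sqrt u$ is an increasing function of $u$. By Lemma \ref{lem:seg}(ii),
$$\hat d(p,x)\leq C\int_0^1\frac{\mathrm ds}{s(1+|\log s|)^{5/4}}\leq C,$$
and likewise $\hat d(p',y)\leq C$. After decreasing $c_0$, Theorem \ref{thm:short} gives $\hat d(x,y)\leq1$. Thus $\hat d(p,p')\leq C$, and Lemma \ref{lem:linear} yields $\ell-2\leq\td(p,p')\leq C$.
\end{proof}

\section{Volume doubling and polynomial growth harmonic functions}\label{sec:proof}

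{\bf Proof of Theorem \ref{thm:main}:}
\begin{proof}
By scaling, it suffices to assume \eqref{H} and to treat radii $r\leq1$.

Suppose first that $M$ is simply connected. Fix $x$, and let $V(s)$ be the $g$-volume of the set of points that are joined to $x$ by a segment of $g$-length less than $s$. Apply Lemma \ref{lem:seg}(iii) to each segment from $x$, stopped at length $2s$ or at its cut point, and average over $[2s/3,s]$. This gives $V(2s)\leq CV(s)$ for $s\leq\ell_0$. By Theorem \ref{thm:length},
$$V_g(B(x,c_0))\leq V(2\ell_0)\leq CV(c_0/2)\leq CV_g(B(x,c_0/2)).$$

For the Poincar\'e inequality we follow the proof of the segment inequality in \cite{CC}. Let $B=B(o,c_0/2)$. Almost every pair $x,y\in B$ is joined by a unique segment, and its $g$-length is at most $\ell_0$. Let $G(x,y)$ be the integral of $|\nabla f|_g\ud s$ over the half of this segment that ends at $y$. Then $|f(x)-f(y)|\leq G(x,y)+G(y,x)$. Fubini's theorem and Lemma \ref{lem:seg}(iii) give
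$$\int_BG(x,y)\ud V_g(y)\leq C\int_{B(x,\ell_0)}|\nabla f|_g\ud V_g .$$
Therefore
$$\int_B|f-f_B|\ud V_g\leq C\int_{B(o,c_0+\ell_0)}|\nabla f|_g\ud V_g .$$
Condition \eqref{H} is preserved when $g$ is multiplied by a constant greater than $1$. So for all $r\leq c_0/2$ we have \eqref{VD}, and we have \eqref{PI} with the ball $B(x,Cr)$ on the right side.

For general $M$ we use the covering argument of \cite{KW}. Let $\bar x$ be a lift of $x$ to the universal cover, and let $N(r)$ be the number of deck transformations that move $\bar x$ by less than $2r$. A point of $B(x,r)$ has at most $N(r)$ lifts in $B(\bar x,r)$ and at least $N(r)$ lifts in $B(\bar x,3r)$. For $r\leq c$, it follows that $N(r)V_g(B(x,r))$ is comparable to $V_g(B(\bar x,r))$. It also follows that, for $F\geq0$ with lift $\bar F$,
$$c\fint_{B(\bar x,r)}\bar F\leq\fint_{B(x,r)}F\leq C\fint_{B(\bar x,3r)}\bar F .$$
Since $N(r)$ is nondecreasing, both inequalities descend to $M$ for $r\leq c$. In a geodesic space, the standard chaining arguments extend them to all $r\leq1$ and remove the dilation of the ball; see \cite{HK} and \cite[Chapter 5]{SC}.
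\end{proof}

{\bf Proof of Corollary \ref{cor:yau}:}
\begin{proof}
Now \eqref{VD} and \eqref{PI} hold for all radii, and they imply the $L^2$ Poincar\'e inequality \cite{HK}. Colding and Minicozzi \cite{CM} bound $\dim\mathcal H_d$ in terms of $d$, the doubling constant and the $L^2$ Poincar\'e constant. This gives (i). By the theorem of Grigor'yan and Saloff-Coste \cite[Chapter 5]{SC}, doubling and the $L^2$ Poincar\'e inequality together are equivalent to the parabolic Harnack inequality and to the two-sided Gaussian bounds. This gives (ii).

For (iii) we argue as in \cite{CS}. Let $f_r(x)$ be the average of $f$ over $B(x,r)$. Then \eqref{VD} and \eqref{PI} give $\|f-f_r\|_1\leq Cr\|\nabla f\|_1$. Take $f=1_\Omega$ and $ar^4=2V_g(\Omega)$. Then $f_r\leq\frac12$, so $V_g(\Omega)\leq Cr|\partial\Omega|_g$.
\end{proof}

{\bf Proof of Corollary \ref{cor:gromov}:}
\begin{proof}
Inequality \eqref{VD} gives uniform bounds for the covering numbers of balls. So (i) follows from Gromov's criterion.

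For (ii), rescale so that \eqref{hyp} holds with $k=1$ and the diameter is at most $\sqrt{\varepsilon_0}$. In the universal cover, every ball of radius $4$ is covered by a universal number of unit balls. The generalized Margulis lemma of Breuillard, Green and Tao \cite{BGT} then gives a universal $\varepsilon>0$ such that the deck transformations moving a given point by less than $\varepsilon$ generate a virtually nilpotent group. If $3\sqrt{\varepsilon_0}<\varepsilon$, they generate $\pi_1(M)$.
\end{proof}

\section{Examples}\label{sec:ex}

We finish with the examples announced in Remark \ref{rem}.

The bound on the scalar curvature is needed. The metric $e^{2|x|^2}|dx|^2$ on $\mr^4$ is complete and has $Q_g=0$. The sphere $\{|x|=t\}$ lies at distance $s\sim e^{t^2}/(2t)$ from the origin, while its intrinsic radius is $te^{t^2}\sim2t^2s$. Hence \eqref{VD} fails for large radii.

The bound on the Q-curvature is needed. The connected sum of two copies of $\mathbb S^3\times\mathbb S^1$ has a metric of positive scalar curvature, and its universal cover has exponential volume growth.

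Finally, the spectral Ricci bound is not enough. On $\mr^3\times\mr$ consider
$$g=|dx|^2+(1+|x|^2)^{\varepsilon}dz^2 .$$
We have $|\Ric_g|\leq C\varepsilon|x|^{-2}$. The volume density is radially increasing in $x$, so Hardy's inequality $\int|\nabla f|_g^2\geq\frac14\int f^2|x|^{-2}$ holds. Thus $-\frac12\Delta_g+\Ric_{\min}\geq0$ for small $\varepsilon>0$. Now fix $x$ with $|x|=r$ large. The points $(x,jr^{1-\varepsilon})$ with $0\leq j\leq r^\varepsilon$ lie in $B(0,3r)$, since they can be reached by travelling first along the axis. Their mutual distances are at least $cr$. So $g$ is not doubling. The axis is a shortcut of the kind that Theorem \ref{thm:length} rules out.

\end{document}
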